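\documentclass[11pt,a4paper]{amsart}
\usepackage[centering, margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathtools}
\usepackage{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\Xt}{\widetilde{X}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
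\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title[Sparse Equidistribution Beyond the Lindel\"{o}f Range]{Sparse Equidistribution of Heegner Points and Closed Geodesics Beyond the Lindel\"{o}f Range}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A conjecture of Michel and Venkatesh predicts that the Heegner points of discriminant $D$ in a coset of a subgroup of the class group equidistribute once the subgroup has $|D|^{\eta}$ elements, however small $\eta > 0$ may be. This is known for $\eta$ close to $\frac12$, and the generalised Lindel\"{o}f hypothesis reaches only $\eta > \frac14$.

We prove the conjecture for every $\eta > 0$ under a condition of Linnik type, namely that the subgroup contains an unbounded number of small split primes. The result covers closed geodesics and nonmaximal orders, and it includes the nonescape of mass. With $k$ fixed primes, every limit measure is within $O_{\eta}(e^{-\eta k/8})$ of the Haar measure. The same bound holds for an arbitrary set of $|D|^{\eta}$ classes, on average over its translates by these primes. The proof combines measure rigidity with a procedure that reconstructs an ideal class one prime at a time.
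\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equidistribution of Cosets}

Let $D$ be a nonsquare discriminant of either sign, not necessarily fundamental, and let $\Cl_D^+$ be the narrow class group of the order $\OO_D$ of discriminant $D$ in $E \coloneqq \Q(\sqrt{D})$. Let $X \cong \SL_2(\R)/\SL_2(\Z)$ be the space of lattices in $\R^2$ up to homothety, which is the unit tangent bundle of the modular surface, and let $\mu_X$ be its Haar probability measure. A class $A \in \Cl_D^+$ determines a circle $\CC_A \subset X$. This is the fibre over a Heegner point if $D < 0$. If $D > 0$, it is a closed geodesic of length $2\log \epsilon_D$, where $\epsilon_D > 1$ is the least unit of norm $1$ in $\OO_D$. For $\Acal \subset \Cl_D^+$, we write $\nu_{\Acal}$ for the uniform probability measure on $\bigcup_{A \in \Acal} \CC_A$ and put
\[\vol(\Acal) \coloneqq \begin{dcases*} |\Acal| & if $D < 0$, \\ |\Acal| \log \epsilon_D & if $D > 0$. \end{dcases*}\]
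The whole class group has volume $|D|^{\frac12 + o(1)}$, and it equidistributes as $|D|$ tends to infinity. For fundamental discriminants, this is Duke's theorem \cite{Duk88}.

Michel and Venkatesh \cite[Conjecture 1]{MV06} conjectured, for Heegner points of fundamental discriminant, that $\nu_{CH} \to \mu_X$ for any cosets $CH$ of subgroups $H$ satisfying
\begin{equation}
\label{eqn:size}
\vol(H) \geq |D|^{\eta}
\end{equation}
with $\eta > 0$ fixed. Subconvexity gives this for $\eta$ slightly less than $\frac12$, as was shown by Harcos and Michel \cite{HM06}; see also \cite[Theorem 7.2]{Ven10}. Humphries and Nordentoft \cite[Theorem 1.3]{HN22} treated the hyperbolic orbifolds bounded by closed geodesics for $\eta > \frac12 - \frac{1}{2826}$, and Humphries and Yang \cite{HY26} have recently reached $\eta > \frac12 - \frac{1}{128}$ for both signs of $D$. These arguments bound each twisted Weyl sum separately, and even the generalised Lindel\"{o}f hypothesis takes them no further than $\eta > \frac14$.

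\subsection{Sparse Equidistribution in the Full Range}

Call a prime $p$ \emph{split} if $(\frac{D}{p}) = 1$, so that $p\OO_D = \pf \overline{\pf}$ with $\pf \neq \overline{\pf}$ invertible. We say that $H$ \emph{contains} a split prime $p$ if it contains the class of $\pf$. Our main result applies for every $\eta > 0$.

\begin{theorem}
\label{thm:coset}
For each $\eta \in (0,\frac12]$, there is a constant $c_{\eta}$ with the following property. Fix $k \geq 5$ distinct primes $p_1,\ldots,p_k$. Let $D$ run through a sequence of discriminants for which these primes are split, with $|D| \to \infty$. For each $D$, choose a coset $CH$ of a subgroup $H \leq \Cl_D^+$ that satisfies \eqref{eqn:size} and contains $p_1,\ldots,p_k$. Then every weak-$\ast$ limit point $\mu$ of the measures $\nu_{CH}$ satisfies
\begin{equation}
\label{eqn:main}
\mu \geq \left(1 - c_{\eta} e^{-\frac{\eta k}{8}}\right) \mu_X.
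\end{equation}
\end{theorem}

The constant is independent of $k$ and of the primes, so we may let $k$ grow.

\begin{corollary}
\label{cor:coset}
Fix $\eta > 0$, and consider a sequence of cosets $CH \subset \Cl_D^+$ satisfying \eqref{eqn:size} with $|D| \to \infty$. Suppose that for every $k$ there is some $z$ such that all but finitely many of the subgroups $H$ contain $k$ split primes less than $z$. Then $\nu_{CH} \to \mu_X$.
\end{corollary}

For trivial $H$, this says that \emph{individual} closed geodesics of length at least $D^{\eta}$ equidistribute when more and more small split primes are principal in the narrow sense. By \cite[Theorem 1.1]{NT25}, Corollary \ref{cor:coset} also passes to the hyperbolic orbifolds of level $1$ in \cite{HN22}, tested against smooth compactly supported functions.

\begin{remark}
We do not prove the conjecture of Michel and Venkatesh in full. Linnik's equidistribution theorems \cite{Lin68} and Khayutin's work on the mixing conjecture \cite{Kha19} require fixed primes to split; we require in addition that they lie in $H$. This is a real restriction. For fundamental $D$, one expects a subgroup containing many small primes to have small index, although for a bounded number of primes this is not known even under the generalised Riemann hypothesis. We obtain no rate of convergence.
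\end{remark}

\begin{remark}
For general orders, some hypothesis beyond \eqref{eqn:size} is necessary once $\eta < \frac14$. Let $\ell$ be prime, let $D = -4\ell^{2(j + j')}$ with $j \geq 1$, and let $H$ be the kernel of the map to the class group of $\Z + \ell^j \sqrt{-1}\,\Z$. Then $|H| = \ell^{j'}$, and each class in $H$ is represented by a lattice of covolume $\ell^{j + j'}$ containing a vector of length $\ell^{j'}$. All of $H$ therefore escapes to the cusp when $j - j' \to \infty$.
\end{remark}

Both hypotheses of Theorem \ref{thm:coset} can be verified for the subgroup generated by very small primes. The bound below is smaller than the bound $O(\log^2 |D|)$ at which the generalised Riemann hypothesis ensures that these primes generate the class group.

\begin{corollary}
\label{cor:small}
Fix $\delta > 0$, and let $H_D$ be generated by the classes of the split prime ideals of norm at most $(\log |D|)^{1 + \delta}$. There is a set of negative discriminants of density one along which $\nu_{CH_D} \to \mu_X$ for every choice of cosets $CH_D$.
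\end{corollary}

\subsection{Sparse Equidistribution of Arbitrary Subsets}

Humphries and Nordentoft ask what can be said about subsets of $\Cl_D^+$ that have no algebraic structure \cite[Question 10.2]{HN22}. Collections of closed geodesics of polynomial volume need not equidistribute \cite{AE16,BK17}. We show that, up to the same error as above, most translates of any such collection by a few fixed primes do. Here the only condition on the primes is that they split. Choose $\pf_i$ above $p_i$, and write $\pf^n \coloneqq \pf_1^{n_1} \cdots \pf_k^{n_k}$ and $[M] \coloneqq \{0,\ldots,M - 1\}$.

\begin{theorem}
\label{thm:subset}
Let $\eta$, $p_1,\ldots,p_k$, and $D$ be as in Theorem \ref{thm:coset}. For each $D$, choose any subset $\Acal \subset \Cl_D^+$ with $\vol(\Acal) \geq |D|^{\eta}$ and an integer $M$, in such a way that $M/\log |D| \to \infty$. Then every weak-$\ast$ limit point $\mu$ of the measures $M^{-k} \sum_{n \in [M]^k} \nu_{\pf^n \Acal}$ satisfies \eqref{eqn:main}. If the discriminants are positive, then for each $f \in C_c(X)$,
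\begin{equation}
\label{eqn:individual}
\limsup_{D \to \infty} \frac{1}{M^k} \sum_{n \in [M]^k} \left|\nu_{\pf^n \Acal}(f) - \mu_X(f)\right| \leq 2 c_{\eta} e^{-\frac{\eta k}{8}} \|f\|_{\infty}.
\end{equation}
\end{theorem}

\subsection{An Overview of the Proofs}

The primes $p_1,\ldots,p_k$ give an action of $\Z^k$ on an extension of $X$. By a theorem of Einsiedler and Lindenstrauss \cite{EL15}, which builds on \cite{Lin06}, each ergodic component of a limit measure either projects to $\mu_X$ or has zero entropy. We must therefore bound the mass of the components of zero entropy and the mass lost to the cusp.

The closest earlier work is that of Einsiedler, Lindenstrauss, Michel, and Venkatesh \cite{ELMV09}. They observed that periodic torus orbits are well separated, so that polynomially large volume forces positive entropy. On a compact quotient, this yields a Haar component of mass $\gg \eta$. It does not control the remaining mass, since entropy is only an average over ergodic components. There are also ad\`{e}lic rigidity theorems that need no entropy hypothesis (see \cite{EL23}), but these assume invariance under a much richer group and concern measures that have lost no mass.

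\subsubsection{Components of Zero Entropy}

An ideal class determines a path in each of the $k$ Bruhat--Tits trees, and it is essentially determined by segments of these paths of total length $\log |D|$. These segments span a box in $\Z^k$. At a point of the box that lies near a component of zero entropy, the next stretch of each path can be predicted from a short list.

The main observation is that a stretch of the $i$-th path is the \emph{same} stretch at every point of a slice of the box. To predict it, we need only a small proportion of that slice to be predictable. We recover the paths one after another, using those already recovered to inspect the slices. If a proportion $\alpha$ of the box is predictable, a suitable choice of base point leaves a proportion of only about $1 - \alpha^{1/k}$ of the stretches unpredicted. This cannot be less than $\eta$, since there are $|D|^{\eta}$ classes to be told apart. Hence $\alpha \leq (1 - \eta)^k$.

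\subsubsection{Escape of Mass}

The cusp is more delicate, as it can carry half of the maximal entropy (cf.\ \cite{ELMV12}): a path is predictable while it ascends but not while it descends. Excursions into the cusp form disjoint polytopes, a picture familiar from Shapira's examples of escape of mass \cite{Sha17}. Here they are $\ell^1$-balls in $\R^k$. The large balls have exponentially small density by Blichfeldt's bound for sphere packings. For the small balls, we use the fact that the volume of an $\ell^1$-ball of high dimension is concentrated near each equator. A covering argument then shows that the slices which meet the balls substantially tend to meet both ascending and descending halves, and the reconstruction goes through.

\section{Lattices and Trees}

\subsection{Ideals and Lattices}

Identify $E \otimes \R$ with $\R^2$ via the two real embeddings of $E$ or via one complex embedding. Then $\CC_A$ consists of the lattices $u\af$ with $\af \in A$ and $u \in E \otimes \R$ of positive norm. Let $Y_D$ be the disjoint union of these circles. By an \emph{arc}, we mean a set $\{uL : u \in U\}$ with $L \in Y_D$, where $U$ is the unit circle if $D < 0$ and $U \coloneqq \{(e^t,e^{-t}) : |t| \leq 1\}$ if $D > 0$. Invertible ideals act on $Y_D$ by multiplication and send arcs to arcs. We deduce all of our results from the following.

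\begin{theorem}
\label{thm:general}
Let $\eta$, $p_1,\ldots,p_k$, and $D$ be as in Theorem \ref{thm:coset}. Let $\nu_D$ be probability measures on $Y_D$ such that
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item every arc has measure $O(|D|^{-\eta})$, and
\item $\|\pf_i \nu_D - \nu_D\| = o(1/\log |D|)$ in total variation for each $i$.
\end{enumerate}
Then every weak-$\ast$ limit point $\mu$ of the measures $\nu_D$ satisfies \eqref{eqn:main}.
\end{theorem}

We assume these hypotheses until the end of Section \ref{sect:cusp}. The notation $o(1)$ refers to $|D| \to \infty$ with all other parameters fixed. By (ii),
\begin{equation}
\label{eqn:invariance}
\|\pf^n \nu_D - \nu_D\| = o(1) \quad \text{uniformly for $n \in \Z^k$ with $n = O(\log |D|)$.}
\end{equation}

\subsection{The Action of the Split Primes}

Let $\Xt$ be the space of homothety classes of tuples $x = (L,(\ell_i^+,\ell_i^-)_{i \leq k})$, where $L \subset \R^2$ is a lattice and $L \otimes \Z_{p_i} = \ell_i^+ \oplus \ell_i^-$ with summands of rank one. The projection $\Xt \to X$ is proper. For $n \in \Z^k$, let $L_n \subset L \otimes \Q$ be the lattice whose completion is $\ell_i^+ \oplus p_i^{n_i} \ell_i^-$ at each $p_i$ and is that of $L$ at all other primes. Equipped with these splittings, $L_n$ defines a point $T^n x \in \Xt$. This is an action of $\Z^k$, whose generators we denote by $T_1,\ldots,T_k$.

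We embed $Y_D$ in $\Xt$ by taking $\ell_i^+$ and $\ell_i^-$ to be the completions of $L$ at $\overline{\pf}_i$ and $\pf_i$ respectively. Then $T^n$ acts on $Y_D$ as multiplication by $\pf^n$. After passing to a subsequence, we may assume that $\nu_D$ converges on $\Xt$ to a measure $\widetilde{\mu}$ of mass at most $1$. This is $\Z^k$-invariant and projects to $\mu$.

Put $G \coloneqq \PGL_2(\R) \times \prod_i \PGL_2(\Q_{p_i})$ and $\Gamma \coloneqq \PGL_2(\Z[\frac{1}{p_1 \cdots p_k}])$. Let $\mathbf{A}$ be the product of the diagonal subgroups of the groups $\PGL_2(\Q_{p_i})$. We use the following case of the measure classification of Einsiedler and Lindenstrauss.

\begin{theorem}[{\cite[Theorem 1.1]{EL15}}]
\label{thm:EL}
Let $k \geq 2$. An $\mathbf{A}$-invariant and ergodic probability measure on $G/\Gamma$ for which some element of $\mathbf{A}$ has positive entropy is invariant under a subgroup of finite index in $G$.
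\end{theorem}

We have $\Xt = \mathbf{A}_0 \backslash G/\Gamma$, where $\mathbf{A}_0$ is the maximal compact subgroup of $\mathbf{A}$, and the action of $\Z^k$ is that of $\mathbf{A}/\mathbf{A}_0$. An ergodic measure on $\Xt$ lifts to an $\mathbf{A}$-invariant and ergodic measure on $G/\Gamma$. A subgroup of finite index in $G$ contains the image of $\SL_2(\R)$, which acts transitively on $X$. The ergodic decomposition therefore gives
\begin{equation}
\label{eqn:decomposition}
\widetilde{\mu} = \mu_0 + \mu_+,
\end{equation}
where $\mu_+$ projects to a multiple of $\mu_X$, while $\mu_0$ is invariant and has zero entropy for every $T_i$.

\subsection{Paths in Trees}

Let $\TT_i$ be the $(p_i + 1)$-regular tree of homothety classes of $\Z_{p_i}$-lattices in $\Q_{p_i}^2$, and let $o_i$ be the class of $\Z_{p_i}^2$. For each $v \in \VV \coloneqq \prod_i \TT_i$, fix a lattice $\Lambda_v \subset \Q^2$ whose completion lies in $v_i$ at each $p_i$ and is $\Z_p^2$ at all other primes $p$. Such a lattice is unique up to homothety.

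A \emph{frame} of $x \in \Xt$ is a matrix $g \in \SL_2(\R)$ such that $L = g\Z^2$, where $L$ is scaled to have covolume $1$. A frame identifies $L \otimes \Z_{p_i}$ with $\Z_{p_i}^2$ and so gives geodesic paths
\[\omega_i : \Z \to \TT_i, \qquad \omega_i(t) \coloneqq [\ell_i^+ \oplus p_i^t \ell_i^-],\]
with $\omega_i(0) = o_i$. Writing $\omega(n) \coloneqq (\omega_i(n_i))_i$, we see that $L_n$ is homothetic to $g\Lambda_{\omega(n)}$. Thus if $g'$ is a frame of $T^n x$ with paths $\omega_i'$, there is some $\gamma \in \GL_2^+(\Q)$ for which
\begin{equation}
\label{eqn:frames}
g^{-1} g' = \frac{\gamma}{\sqrt{\det \gamma}}, \qquad \gamma \Z^2 = \Lambda_{\omega(n)}, \qquad \omega_i(n_i + t) = \gamma \omega_i'(t).
\end{equation}

The arithmetic input is the following weak form of Linnik's basic lemma. Arguments of this kind go back to \cite{Lin68}; see also \cite{ELMV09}.

\begin{lemma}
\label{lem:separation}
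Let $\Omega \subset \SL_2(\R)$ be bounded and let $|D|$ be large in terms of $\Omega$. Let $a_i^{\pm} \geq 0$ be integers with $\prod_i p_i^{a_i^+ + a_i^-} \geq |D| \log |D|$. The points of $Y_D$ having a frame in $\Omega$ for which the $2k$ vertices $\omega_i(\pm a_i^{\pm})$ take prescribed values are covered by $O_{\Omega}(1)$ arcs.
\end{lemma}

\begin{proof}
Let $g$ be such a frame, and let $J$ be the matrix of multiplication by $\sqrt{D}$ in this frame. It is integral, has trace zero, satisfies $J^2 = D$, and has entries $O_{\Omega}(\sqrt{|D|})$. It acts on $\ell_i^{\pm}$ as $\pm s_i$, where $s_i \in \Z_{p_i}$ is the image of $\sqrt{D}$ in the completion at $\overline{\pf}_i$.

Let $g'$ and $J'$ come from a second such point, and put $\Delta \coloneqq J - J'$. The vertex $\omega_i(\pm a_i^{\pm})$ determines $\ell_i^{\pm}$ modulo $p_i^{a_i^{\pm}}$, so $\Delta \ell_i^{\pm} \subset p_i^{a_i^{\pm}} \Z_{p_i}^2$. Hence $\prod_i p_i^{a_i^+ + a_i^-}$ divides $\det \Delta = O_{\Omega}(|D|)$, which must vanish. As $\Delta$ has trace zero, $\Delta^2 = 0$, and then $(J - \Delta)^2 = J^2$ gives $J\Delta = -\Delta J$. If $\Delta$ were nonzero, $J$ would preserve the rational line $\ker \Delta$, contrary to $D$ being a nonsquare. Therefore $J = J'$. This means that $g' g^{-1}$ is multiplication by an element of $E \otimes \R$ of norm $1$, and this element lies in a bounded set.
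\end{proof}

\section{Reconstruction of an Ideal Class}

We traverse the paths in long stretches of nearly equal logarithmic length. Let $m \geq 1$ be a parameter, and put
\[P \coloneqq \max_i \log p_i, \qquad m_i \coloneqq \left\lceil \frac{m}{\log p_i} \right\rceil, \qquad \lambda_i \coloneqq m_i \log p_i \in [m,m + P].\]
Write $S^n \coloneqq T^{(m_1 n_1,\ldots,m_k n_k)}$ and
\[N \coloneqq 1 + \left\lceil \frac{\log(|D| \log |D|)}{km} \right\rceil,\]
so that $kmN = (1 + o(1)) \log |D|$.

Suppose that we are given $x \in Y_D$, a \emph{base point} $y \in [N]^k$, and a frame of $S^y x$ with paths $\omega_i$. Put $\sigma_i(t) \coloneqq \omega_i(m_i(t - y_i))$. Then $\sigma_i(y_i) = o_i$, and $\sigma(n) \coloneqq (\sigma_i(n_i))_i \in \VV$ is the vertex corresponding to $S^n x$. A \emph{step} is a triple $(i,t,\pm)$ with $t, t \pm 1 \in [N]$ and $\pm(t - y_i) \geq 0$. For each $i$ there are $N - 1$ steps, all directed away from $y_i$.

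\begin{definition}
A \emph{predictor of size $R \geq 1$} assigns to each $v \in \VV$ and each $i \leq k$ a set $\LL_i(v) \subset \TT_i$ of at most $R$ vertices. Given a predictor and $\beta \in (0,1)$, the step $(i,t,\pm)$ is \emph{cheap} if
\[\sigma_i(t \pm 1) \in \LL_i\big(\sigma(n_1,\ldots,n_{i - 1},t,y_{i + 1},\ldots,y_k)\big)\]
for at least $\beta N^{i - 1}$ tuples $(n_1,\ldots,n_{i - 1}) \in [N]^{i - 1}$. Otherwise it is \emph{expensive}.
\end{definition}

\begin{proposition}
\label{prop:reconstruction}
Fix $m$, $\beta$, a predictor of size $R$, a bounded set $\Omega \subset \SL_2(\R)$, and $b \geq 0$. Suppose that for all $x$ in a set whose $\nu_D$-measure is bounded away from zero as $|D| \to \infty$, there is a base point $y$ and a frame $g \in \Omega$ of $S^y x$ for which at most $bN$ steps are expensive. Then
\[\eta \leq \frac{b}{k} + \frac{\log(4R/\beta) + P}{m}.\]
\end{proposition}

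\begin{proof}
We count the possibilities for $y$ and for the restrictions of $\sigma_1,\ldots,\sigma_k$ to $[N]$. There are $N^k$ choices of $y$ and at most $2^{kN}$ choices of the set of expensive steps. We then determine $\sigma_1,\ldots,\sigma_k$ in this order, working outwards from $y_i$ in the case of $\sigma_i$.

When we reach the step $(i,t,\pm)$, we know $\sigma_j$ on $[N]$ for $j < i$, we know $\sigma_i(t)$, and we know that $\sigma_j(y_j) = o_j$ for $j > i$. All $N^{i - 1}$ lists in the definition of cheapness are therefore known. At most $R/\beta$ vertices belong to a proportion at least $\beta$ of these lists, so a cheap step leaves at most $R/\beta$ choices for $\sigma_i(t \pm 1)$. An expensive step leaves at most $(p_i + 1) p_i^{m_i - 1} \leq 2e^{m + P}$ choices. The total number of possibilities is at most
\[N^k \left(\frac{4Re^P}{\beta}\right)^{kN} e^{bmN} = |D|^{\frac{b}{k} + \frac{\log(4R/\beta) + P}{m} + o(1)}.\]

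Since $\prod_i p_i^{m_i(N - 1)} \geq |D| \log |D|$, Lemma \ref{lem:separation} shows that each possibility confines $S^y x$, and hence $x$, to $O_{\Omega}(1)$ arcs. Each arc has measure $O(|D|^{-\eta})$, and the result follows.
\end{proof}

\section{Components of Zero Entropy}

\subsection{Short Lists}

We first turn zero entropy into a property that persists on an open set, and which is therefore inherited by the measures $\nu_D$.

\begin{lemma}
\label{lem:lists}
Suppose that $\alpha \coloneqq \mu_0(\Xt) > 0$, and let $\e > 0$. There is a bounded open set $\Omega \subset \SL_2(\R)$ such that for all large $m$, there are sets $\LL_i \subset \TT_i$ of size at most $2e^{\e m}$ for which the open set
\[W \coloneqq \{x \in \Xt : \text{$x$ has a frame in $\Omega$ with $\omega_i(m_i), \omega_i(-m_i) \in \LL_i$ for all $i$}\}\]
satisfies $\mu_0(W) > \alpha - \e$.
\end{lemma}

\begin{proof}
Choose a Minkowski-reduced frame $g(x)$ of $x$ in a Borel manner, and choose $\Omega$ so that $g(x) \in \Omega$ outside a set of $\mu_0$-measure less than $\e/2$. Fix $i$ and a sign. We have
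\[g(T_i^{\pm 1} x) = p_i^{-1/2} g(x) \gamma(x)\]
with $\gamma(x)$ integral of determinant $p_i$. By the finiteness property of Siegel sets, only finitely many integral matrices of a given determinant carry one reduced basis to another, so $\gamma$ takes finitely many values. By \eqref{eqn:frames}, the path attached to $g(x)$ satisfies
\[\omega_i(\pm m_i) = \gamma(x) \gamma(T_i^{\pm 1} x) \cdots \gamma(T_i^{\pm(m_i - 1)} x) \, o_i.\]
As $T_i^{\pm 1}$ has zero entropy, this random variable has Shannon entropy $o(m)$ with respect to $\mu_0/\alpha$ as $m \to \infty$. By Markov's inequality, its values of probability less than $e^{-\e m}$ have total probability tending to zero. We take $\LL_i$ to consist of the remaining values, for both signs. The set $W$ is open because $\omega_i(\pm m_i)$ depends only on $\ell_i^{\pm}$ modulo $p_i^{m_i}$.
\end{proof}

\subsection{The Choice of Base Point}

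The next lemma is a greedy form of the chain rule for entropy, in the spirit of the Loomis--Whitney inequality.

\begin{lemma}
\label{lem:greedy}
Let $0 < \beta < a$, and let $Z \subset [N]^k$ have density at least $a$. There is some $y \in Z$ with the following property. Let $F_i(t)$ be the density of $Z$ in the slice $[N]^{i - 1} \times \{(t,y_{i + 1},\ldots,y_k)\}$, and let $b_i$ be the proportion of $t \in [N]$ for which $F_i(t) < \beta$. Then $F_i(y_i) \geq a$ for every $i$, and
\[\frac{1}{k} \sum_{i = 1}^{k} b_i \leq 1 - a^{\frac{1}{k}} \left(1 - \frac{\beta}{a}\right).\]
\end{lemma}

\begin{proof}
Choose $y_k,y_{k - 1},\ldots,y_1$ in turn so that $y_i$ maximises $F_i$. Put $d_i \coloneqq F_i(y_i)$, and let $d_{k + 1}$ be the density of $Z$. The mean of $F_i$ is $d_{i + 1}$, so $a \leq d_{k + 1} \leq \cdots \leq d_1$. As $d_1 \in \{0,1\}$, we have $d_1 = 1$ and $y \in Z$. Moreover $d_{i + 1} \leq \beta + (1 - b_i) d_i$, whence
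\[\left(1 - \frac{\beta}{a}\right) d_{i + 1} \leq (1 - b_i) d_i.\]
Multiplying gives $\prod_i (1 - b_i) \geq a (1 - \beta/a)^k$, and we conclude by the inequality of arithmetic and geometric means.
\end{proof}

\begin{proposition}
\label{prop:zero}
We have that $\mu_0(\Xt) \leq (1 - \eta)^k$.
\end{proposition}

\begin{proof}
We may assume that $\alpha \coloneqq \mu_0(\Xt) > 0$. Let $0 < \e < \alpha/2$, put $a \coloneqq \alpha - 2\e$, and let $0 < \beta < a$. Take $\Omega$, $m$, $\LL_i$, and $W$ as in Lemma \ref{lem:lists}. For $v \in \VV$, let $\LL_i(v)$ be the union of the sets $\gamma \LL_i$ over all $\gamma \in \GL_2^+(\Q)$ with $\gamma \Z^2 = \Lambda_v$ and $\gamma/\sqrt{\det \gamma} \in \Omega^{-1} \Omega$. Two such matrices differ by an element of $\SL_2(\Z)$ in a fixed bounded set, so this is a predictor of size $R = O_{\Omega}(e^{\e m})$.

As $W$ is open, $\liminf \nu_D(W) \geq \widetilde{\mu}(W) > \alpha - \e$. By \eqref{eqn:invariance}, the mean density of
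\[Z_x \coloneqq \{n \in [N]^k : S^n x \in W\}\]
exceeds $\alpha - \e$ for large $|D|$. Hence $Z_x$ has density at least $a$ for all $x$ in a set of measure at least $\e$.

For such $x$, take $y \in Z_x$ as in Lemma \ref{lem:greedy} and a frame $g \in \Omega$ of $S^y x$. If $n \in Z_x$, then $\sigma_i(n_i \pm 1) \in \LL_i(\sigma(n))$ by \eqref{eqn:frames} and the definition of $W$. A step $(i,t,\pm)$ can thus be expensive only if $F_i(t) < \beta$. In this case $t \neq y_i$, so only one step in the $i$-th direction starts at $t$. There are consequently at most $N \sum_i b_i$ expensive steps. We apply Proposition \ref{prop:reconstruction} and let $m \to \infty$, recalling that $\Omega$ does not depend on $m$. This gives
\[\eta \leq 1 - a^{\frac{1}{k}} \left(1 - \frac{\beta}{a}\right) + \e.\]
Letting $\beta$ and then $\e$ tend to zero, we find that $\alpha^{1/k} \leq 1 - \eta$.
\end{proof}

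\section{Escape of Mass}
\label{sect:cusp}

\subsection{Excursions into the Cusp}

Equip $\R^k$ with the norm $\|u\| \coloneqq \sum_i \lambda_i |u_i|$, and put $\lambda \coloneqq \sum_i \lambda_i$. Let $x \in Y_D$ have underlying lattice $L$, and let $w$ be a line in $L \otimes \Q$. For a lattice $L' \subset L \otimes \Q$, the \emph{height of $w$ in $L'$} is $\log(\covol(L')/|w'|^2)$, where $w'$ generates $w \cap L'$. For $n \in \Z^k$, let $h_w(n)$ be the height of $w$ in the lattice underlying $S^n x$.

\begin{lemma}
\label{lem:balls}
There are $\xi_w \in \R^k$ and $r_w \leq \frac12 \log |D|$ such that $h_w(n) = r_w - \|n - \xi_w\|$. Extend $h_w$ to $\R^k$ by this formula, and put $B_w(s) \coloneqq \{u \in \R^k : h_w(u) > s\}$.
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item The balls $B_w(0)$ are pairwise disjoint.
\item Let $L'$ underlie $S^n x$ and let $w'$ generate $w \cap L'$. If $\pm(\xi_{w,i} - n_i) \geq 1$, then the lattice underlying $T_i^{\pm m_i} S^n x$ is homothetic to $\Z w' + p_i^{m_i} L'$.
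\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_0$ generate $w \cap L$, and let $v_i^{\pm}$ be the valuation of its component in $\ell_i^{\pm}$. These are finite, since multiplication by $\sqrt{D}$ has no eigenvector in $L \otimes \Q$. For $j \in \Z^k$, the components of $w_0$ have valuations $v_i^+$ and $v_i^- - j_i$ relative to $L_j$. The height of $w$ in $L_j$ is therefore a constant plus
\[\sum_i \left(j_i + 2\min\{v_i^+,v_i^- - j_i\}\right) \log p_i = \sum_i \left(v_i^+ + v_i^- - |j_i - j_i^{\ast}|\right) \log p_i, \qquad j_i^{\ast} \coloneqq v_i^- - v_i^+.\]
This gives the formula for $h_w$, with $\xi_{w,i} = j_i^{\ast}/m_i$ and with $r_w$ the height of $w$ in $L_{j^{\ast}}$. If $w'$ is a nonzero vector of $L_{j^{\ast}}$, then $w'$ and $\sqrt{D} w'$ span a sublattice of covolume at most $\sqrt{|D|} |w'|^2$. Hence $r_w \leq \frac12 \log |D|$.

The heights of two distinct lines $w$ and $\widetilde{w}$ in one lattice have nonpositive sum. Applying this to $L_{j^{\ast}}$ gives $r_w + r_{\widetilde{w}} \leq \|\xi_w - \xi_{\widetilde{w}}\|$, which proves (1). Under the hypothesis of (2), the component of $w'$ in the summand of $L' \otimes \Z_{p_i}$ labelled $\pm$ is a generator, and the other component has valuation at least $m_i$. Thus $\Z w' + p_i^{m_i} L'$ arises from $L'$ by multiplying the summand labelled $\mp$ by $p_i^{m_i}$, which proves (2).
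\end{proof}

Replacing $x$ by $S^n x$ translates these balls by $-n$ and does not alter their radii. We call $w$ \emph{large} if $r_w > k^{-3} \log |D|$, and \emph{small} otherwise.

\subsection{Large Excursions}

\begin{lemma}
\label{lem:large}
There is a number $\theta_k \ll e^{-k/16}$, depending only on $k$ and with an absolute implied constant, such that
\[\nu_D\{x \in Y_D : \text{$h_w(0) > \lambda$ for some large $w$}\} \leq \theta_k + o(1).\]
\end{lemma}

\begin{proof}
If $S^n x$ lies in this set, then the cell $n + [0,1)^k$ lies in a ball $B_w(0)$ attached to $x$ with $w$ large. By \eqref{eqn:invariance}, it suffices to show that these balls cover a proportion at most $\theta_k$ of the box $\{u : |\lambda_i u_i| \leq k \log |D| \text{ for all $i$}\}$. Rescale the coordinates so that the norm is the usual $\ell^1$-norm and the box is a cube. The balls that meet this cube lie in its dilate by $1 + \frac1k$, whose volume is larger by a factor less than $e$.

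Divide the possible radii into $O(k \log k)$ ranges $[r,(1 + \frac1k) r)$. Each ball in such a range contains a Euclidean ball of radius $r/\sqrt{k}$. By Stirling's formula, the ratio of their volumes is at most
\[e \, \frac{2^k}{k!} \cdot \frac{k^{k/2} \, \Gamma(1 + \frac{k}{2})}{\pi^{k/2}} \ll \left(\frac{2e}{\pi}\right)^{\frac{k}{2}}.\]
These Euclidean balls are disjoint by Lemma \ref{lem:balls} (1). Blichfeldt \cite{Bli29} proved that a packing of $\R^k$ by congruent Euclidean balls has density at most $(k + 2) 2^{-(k + 2)/2}$. By periodic repetition, the same holds for a packing of a cube. The proportion covered is therefore $O(k^3 (e/\pi)^{k/2})$, and $\frac12 \log \frac{\pi}{e} > \frac{1}{16}$.
\end{proof}

\subsection{Small Excursions}

The following inequality replaces the bound $d_{i + 1} \leq \beta + (1 - b_i) d_i$ in the proof of Lemma \ref{lem:greedy}. It is the step at which we use that the dimension is large.

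\begin{lemma}
\label{lem:slices}
Let $2 \leq i \leq k$, $0 < \delta \leq \frac12$, and $\beta > 0$. Consider finitely many pairs $K \subset K^{\ast} \subset (0,N)^i$ of concentric open balls for the norm $\sum_{j \leq i} \lambda_j |u_j|$. Suppose that the $K^{\ast}$ are disjoint and that each has half-width at least $2/\delta$ in the last coordinate. In the slice $u_i = t$ of $[0,N)^i$,
\begin{itemize}
\item let $F(t)$ be the density of the union of the $K$, and
\item let $F^{\pm}(t)$ be the density of the union of those $K^{\ast}$ whose centre $\xi$ satisfies $\pm(\xi_i - t) \geq 2$.
\end{itemize}
Put $\Theta \coloneqq \{t \in [0,N) : \min\{F^+(t),F^-(t)\} < \beta\}$, and let $\overline{F}$ be the mean of $F$. Then
\[\left(1 - 2(1 - \delta)^i\right) \overline{F} \leq \left(1 - \frac{|\Theta|}{N} + 24\delta\right) \max F + \frac{2^{i + 1} \beta}{\delta}.\]
\end{lemma}

\begin{proof}
Put $\Theta^{\pm} \coloneqq \{t \in [0,N) : F^{\pm}(t) < \beta\}$. To a pair with centre $\xi$, for which $K^{\ast}$ has half-width $\rho$ in the last coordinate, attach the interval
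\[I \coloneqq \left(\xi_i - \frac{\rho}{2}, \xi_i + \delta \rho\right) \subset (0,N).\]
Call the pair \emph{heavy} if $|\Theta^+ \cap I| > 3\delta \rho$.

For a heavy pair, $\Theta^+$ meets $(\xi_i - \frac{\rho}{2},\xi_i - 2]$ in measure at least $\delta \rho$, since $\delta \rho \geq 2$. Over this interval, each slice of $K^{\ast}$ has at least $2^{1 - i}$ times the volume of the central slice. The latter volume is $i \vol(K^{\ast})/(2\rho)$. The pair thus contributes at least $2^{-i} \delta \vol(K^{\ast})$ to the quantity $N^{i - 1} \int_{\Theta^+} F^+ \leq \beta N^i$. It follows that the heavy balls have total volume at most $2^i \beta N^i/\delta$.

Every other pair satisfies $|\Theta^+ \cap I| \leq 6\delta |I|$. Any finite family of intervals has a subfamily with the same union that covers no point more than twice. Hence $\Theta^+$ meets the union of these intervals in measure at most $12\delta N$. Furthermore, the part of $K$ lying over the complement of $I$ has volume at most $(1 - \delta)^i \vol(K)$, because there $|u_i - \xi_i|$ is at least $\delta$ times the half-width of $K$. Adding the three contributions gives
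\[\frac{1}{N} \int_{\Theta^+} F(t) \, dt \leq \frac{2^i \beta}{\delta} + 12\delta \max F + (1 - \delta)^i \, \overline{F}.\]
By symmetry, the same holds for $\Theta^-$. Outside $\Theta = \Theta^+ \cup \Theta^-$, we bound $F$ by its maximum.
\end{proof}

\begin{proposition}
\label{prop:escape}
We have that $1 - \mu(X) \ll_{\eta} e^{-\eta k/8}$.
\end{proposition}

\begin{proof}
Put $\delta \coloneqq \eta/48$, and choose an integer $i_0 \geq 2$, depending only on $\eta$, with $3(1 - \delta)^{i_0} \leq \delta/2$. Define $a$ by
\[1 - \mu(X) = \theta_k + 9a.\]
Since $\theta_k \ll e^{-k/16} \leq e^{-\eta k/8}$, we may assume that $a > 0$ and $k > i_0$. Put $\beta \coloneqq 2^{-k - 1} \delta (1 - \delta)^k a$.

We use the following predictor of size $1$. For $v \in \VV$, pick a shortest nonzero vector $w_v \in \Lambda_v$, and let $\LL_i(v)$ consist of the class of the completion at $p_i$ of $\Z w_v + p_i^{m_i} \Lambda_v$.

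Fix $m$. By Mahler's criterion, there is a bounded set $\Omega$ containing a frame of every lattice in which some line has height in $[-\lambda,\lambda]$. Choose $s \geq 2\lambda/\delta$ so large that a line of height greater than $s - \lambda$ in a lattice $g\Lambda$, with $g \in \Omega$, corresponds to a line of positive height in $\Lambda$. A line of positive height contains all of the shortest vectors.

\emph{A dense family of small balls.} The lattices in which every line has height at most $3s$ form a compact set, whose $\nu_D$-measure is at most $\mu(X) + o(1)$. By Lemma \ref{lem:large}, the set
\[\EE \coloneqq \{x \in Y_D : \text{$h_w(0) > 3s$ for some small $w$}\}\]
has measure at least $9a - o(1)$. For $x \in Y_D$, call $w$ \emph{interior} if $r_w > 2s$ and the closure of $B_w(0)$ lies in $(0,N)^k$. By disjointness, there are finitely many such $w$. Let $Z_x$ be the union of the balls $B_w(2s)$ with $w$ interior.

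If $w$ is small, then $B_w(0)$ has width at most $2k^{-3} m^{-1} \log |D| \leq 2N/k^2 < N/(2k)$ in each coordinate, as $k \geq 5$. Thus $n + [0,1)^k \subset Z_x$ whenever $S^n x \in \EE$ and every coordinate of $n$ lies in $[\frac{N}{2k},N - \frac{N}{2k}]$. By \eqref{eqn:invariance}, the mean density of $Z_x$ in $[0,N)^k$ is at least $9a(1 - \frac1k)^k - o(1) \geq 2a$ for large $|D|$. Hence $Z_x$ has density at least $a$ for all $x$ in a set of measure at least $a$. Fix such an $x$.

\emph{The base point.} Choose real numbers $z_k,z_{k - 1},\ldots,z_2$ in turn so that $z_i$ maximises the density $F_i(t)$ of $Z_x$ in the slice $[0,N)^{i - 1} \times \{(t,z_{i + 1},\ldots,z_k)\}$. Put $d_i \coloneqq F_i(z_i)$, and let $d_{k + 1}$ be the density of $Z_x$. The mean of $F_i$ is $d_{i + 1}$, so $a \leq d_{k + 1} \leq \cdots \leq d_2 \leq 1$. In particular, the line $\R \times \{(z_2,\ldots,z_k)\}$ meets $B_w(2s)$ for some interior $w$, and we may choose $z_1 \in (0,N)$ with $h_w(z) = 0$. Let $y \in [N]^k$ be the integer part of $z$. Then $|h_w(y)| \leq \lambda$, so $S^y x$ has a frame $g \in \Omega$.

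For $i_0 < i \leq k$, apply Lemma \ref{lem:slices} to the sections $K \subset K^{\ast}$ of the interior balls $B_w(2s) \subset B_w(s)$ by $\R^i \times \{(z_{i + 1},\ldots,z_k)\}$, omitting the pairs with $K$ empty. Each $K^{\ast}$ has half-width at least $s/\lambda_i \geq 2/\delta$. Denote the resulting set $\Theta$ by $\Theta_i$, and put $b_i \coloneqq |\Theta_i|/N$. By our choice of $\beta$,
\[\left(1 - 3(1 - \delta)^i\right) d_{i + 1} \leq (1 - b_i + 24\delta) d_i \leq e^{24\delta - b_i} d_i.\]
We multiply these inequalities and use $\sum_{i > i_0} 3(1 - \delta)^i \leq \frac12$ to obtain
\begin{equation}
\label{eqn:sumb}
\sum_{i_0 < i \leq k} b_i \leq \frac{\eta k}{2} + \log \frac{2}{a}.
\end{equation}

\emph{The expensive steps.} We claim that a step $(i,t,\pm)$ with $i > i_0$ is cheap unless $[t,t + 1) \subset \Theta_i$. Indeed, suppose that $t' \in [t,t + 1)$ and $F^{\pm}(t') \geq \beta$. Let $u = (u_1,\ldots,u_{i - 1},t',z_{i + 1},\ldots,z_k)$ be a point counted by $F^{\pm}(t')$, so that $h_w(u) > s$ and $\pm(\xi_{w,i} - t') \geq 2$ for some $w$. Its integer part $n = (n_1,\ldots,n_{i - 1},t,y_{i + 1},\ldots,y_k)$ satisfies
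\[h_w(n) > s - \lambda, \qquad \pm(\xi_{w,i} - t) \geq 1.\]
The first inequality and the choice of $s$ show that $w$ corresponds under $g$ to the line through $w_{\sigma(n)}$. The second inequality and Lemma \ref{lem:balls} (2) then give $\sigma_i(t \pm 1) \in \LL_i(\sigma(n))$. The tuples $(u_1,\ldots,u_{i - 1})$ in question fill a volume of at least $\beta N^{i - 1}$, so they have at least this many integer parts. This proves the claim.

There are therefore at most $b_i N + 1$ expensive steps in each direction $i > i_0$, and at most $N$ in each of the others. By \eqref{eqn:sumb}, Proposition \ref{prop:reconstruction} applies with $R = 1$ and
\[b = i_0 + 1 + \frac{\eta k}{2} + \log \frac{2}{a}.\]
Neither $b$ nor $\beta$ depends on $m$. Letting $m \to \infty$ gives $\eta k \leq b$, that is, $a \leq 2e^{i_0 + 1 - \eta k/2}$.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:general}]
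By Propositions \ref{prop:zero} and \ref{prop:escape}, the measure $\mu_+$ in \eqref{eqn:decomposition} has mass at least $1 - (1 - \eta)^k - O_{\eta}(e^{-\eta k/8})$. Its projection to $X$ is a multiple of $\mu_X$ that is bounded above by $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coset} and Corollary \ref{cor:coset}]
For any $\Acal \subset \Cl_D^+$, an arc has $\nu_{\Acal}$-measure $O(1/\vol(\Acal))$. The measure $\nu_{CH}$ is invariant under each $\pf_i$, so Theorem \ref{thm:coset} follows from Theorem \ref{thm:general}.

For the corollary, we may assume that $\eta \leq \frac12$. Let $\mu$ be the limit along a subsequence. For each $k \geq 5$, there is a further subsequence along which $H$ contains the same $k$ split primes. Thus \eqref{eqn:main} holds for every $k \geq 5$, so that $\mu \geq \mu_X$. Since $\mu(X) \leq 1$, we have $\mu = \mu_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subset}]
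The measures $\nu_D \coloneqq M^{-k} \sum_{n \in [M]^k} \nu_{\pf^n \Acal}$ give mass $O(|D|^{-\eta})$ to each arc and satisfy $\|\pf_i \nu_D - \nu_D\| \leq 2/M$. Theorem \ref{thm:general} gives the first assertion.

Now let $D > 0$. Let $f_{\tau}$ be the average of $f$ along the geodesic flow for time $\tau$, and put $\phi \coloneqq |f_{\tau} - \mu_X(f)|$. Each $\nu_{\pf^n \Acal}$ is invariant under the flow, so the average in \eqref{eqn:individual} is at most $\nu_D(\phi)$. Applying \eqref{eqn:main} to the nonnegative continuous function $2\|f\|_{\infty} - \phi$, we find that
\[\limsup_{D \to \infty} \nu_D(\phi) \leq \mu_X(\phi) + 2 c_{\eta} e^{-\frac{\eta k}{8}} \|f\|_{\infty}.\]
By the ergodicity of the geodesic flow, $\mu_X(\phi) \to 0$ as $\tau \to \infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
Consider the negative discriminants with $Y < |D| \leq 2Y$, and let $10 \leq z \leq (\log Y)^{1 + \delta}$. Expanding the square and using periodicity gives
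\[\sum_D \bigg|\sum_{2 < p \leq z} \left(\frac{D}{p}\right)\bigg|^2 \ll Y \pi(z) + z^2 \pi(z)^2 \ll_{\delta} Y \pi(z).\]
On average, $D$ has $O(\log \log z)$ prime divisors up to $z$. It follows that all but $O_{\delta}(Y \log \log z/\pi(z))$ of these discriminants have at least $\pi(z)/3$ split primes up to $z$.

First take $z = (\log Y)^{1 + \delta}$ and $j \coloneqq \lfloor \log(\sqrt{Y}/2)/\log z \rfloor$. Products of prime ideals above $j$ distinct split primes up to $z$ are primitive ideals of norm less than $\sqrt{|D|}/2$. They correspond to reduced forms, so those of distinct norms lie in distinct classes. Outside a set of density zero, we therefore have
\[|H_D| \geq \left(\frac{\pi(z)}{3j}\right)^j = |D|^{\frac{\delta}{2 + 2\delta} + o(1)},\]
and \eqref{eqn:size} holds with $\eta = \delta/(3 + 3\delta)$.

Next fix $f \in C_c(X)$ and $\e > 0$, and take $z$ to be a large constant. Outside a set of upper density $O_{\delta}(\log \log z/\pi(z))$, the group $H_D$ contains one of finitely many sets of $k = \lceil \pi(z)/3 \rceil$ split primes. Theorem \ref{thm:coset} shows that $\max_C |\nu_{CH_D}(f) - \mu_X(f)| \leq \e$ for all such $D$ that satisfy \eqref{eqn:size} and are sufficiently large. Letting $z \to \infty$, we see that this inequality fails only on a set of density zero. A diagonal argument over $\e$ and a countable dense set of functions $f$ completes the proof.
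\end{proof}

\section{Questions}

Two problems lie between Theorem \ref{thm:coset} and the conjecture of Michel and Venkatesh.

\begin{question}
For fundamental discriminants, does a fixed number of split primes in $H$ suffice for equidistribution?
\end{question}

Propositions \ref{prop:zero} and \ref{prop:escape} use nothing about $H$ other than its size and the primes that it contains. To remove the exponentially small error, one might hope to exploit invariance under the rest of $H$.

\begin{question}
Does Corollary \ref{cor:coset} remain true if the primes in $H$ are only required to have size $|D|^{o(1)}$?
\end{question}

Our primes must stay fixed while $|D|$ grows because Theorem \ref{thm:EL} is applied to a limit measure. A version of that theorem which is uniform in the primes would be the natural replacement.

\begin{thebibliography}{ELMV12}

\bibitem[AE16]{AE16} M. Aka and M. Einsiedler, \emph{Duke's theorem for subcollections}, Ergodic Theory Dynam. Systems \textbf{36} (2016), 335--342.

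\bibitem[Bli29]{Bli29} H. F. Blichfeldt, \emph{The minimum value of quadratic forms, and the closest packing of spheres}, Math. Ann. \textbf{101} (1929), 605--608.

\bibitem[BK17]{BK17} J. Bourgain and A. Kontorovich, \emph{Beyond expansion II: low-lying fundamental geodesics}, J. Eur. Math. Soc. \textbf{19} (2017), 1331--1359.

\bibitem[Duk88]{Duk88} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.

\bibitem[EL15]{EL15} M. Einsiedler and E. Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. \textbf{181} (2015), 993--1031.

\bibitem[EL23]{EL23} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity of non-maximal torus actions, unipotent quantitative recurrence, and Diophantine approximations}, arXiv:2307.04163.

\bibitem[ELMV09]{ELMV09} M. Einsiedler, E. Lindenstrauss, Ph. Michel, and A. Venkatesh, \emph{Distribution of periodic torus orbits on homogeneous spaces}, Duke Math. J. \textbf{148} (2009), 119--174.

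\bibitem[ELMV12]{ELMV12} M. Einsiedler, E. Lindenstrauss, Ph. Michel, and A. Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. \textbf{58} (2012), 249--313.

\bibitem[HM06]{HM06} G. Harcos and Ph. Michel, \emph{The subconvexity problem for Rankin--Selberg $L$-functions and equidistribution of Heegner points. II}, Invent. Math. \textbf{163} (2006), 581--655.

\bibitem[HN22]{HN22} P. Humphries and A. C. Nordentoft, \emph{Sparse equidistribution of geometric invariants of real quadratic fields}, arXiv:2211.05890.

\bibitem[HY26]{HY26} P. Humphries and L. Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451.

\bibitem[Kha19]{Kha19} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. \textbf{189} (2019), 145--276.

\bibitem[Lin06]{Lin06} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

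\bibitem[Lin68]{Lin68} Yu. V. Linnik, \emph{Ergodic Properties of Algebraic Fields}, Ergeb. Math. Grenzgeb. \textbf{45}, Springer, 1968.

\bibitem[MV06]{MV06} Ph. Michel and A. Venkatesh, \emph{Equidistribution, $L$-functions and ergodic theory: on some problems of Yu. Linnik}, Proceedings of the International Congress of Mathematicians (Madrid, 2006), Vol. II, 421--457.

\bibitem[NT25]{NT25} A. C. Nordentoft and S. P. Tan, \emph{Equidistribution of partial coverings from closed geodesics}, arXiv:2502.08472.

\bibitem[Sha17]{Sha17} U. Shapira, \emph{Full escape of mass for the diagonal group}, Int. Math. Res. Not. (2017), 4704--4731.

\bibitem[Ven10]{Ven10} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\end{thebibliography}

\end{document}
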